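# Theta lifting preserves unitarity beyond the last real pole of the standard L-function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an orthogonal–symplectic, orthogonal–metaplectic or unitary dual pair $(G,H)$ over a $p$-adic field, of relative size $l\ge 0$. We prove that the big theta lift of an irreducible unitary representation $\pi$ of $G$ is zero, or irreducible and unitary, whenever the standard $L$-function of $\pi$ has no real pole $s\ge (l+1)/2$. No stable-range, temperedness or convergence hypothesis is needed. For arbitrary irreducible $\pi$, a nonzero small theta lift has multiplicity one in the big one. If the $L$-function is holomorphic at the single point $(l+1)/2$, the two lifts coincide and all higher theta lifts vanish.

## 1. Introduction

### 1.1 Setting

Let $F$ be a non-archimedean local field of characteristic $0$ and any residue characteristic. Let $E$ be $F$ or a quadratic extension, and put $\nu=|\cdot|_E$. Let $V$ be an $\epsilon$-Hermitian space of dimension $m$ and $W$ a $(-\epsilon)$-Hermitian space of dimension $n$ over $E$.

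Let $G$ and $H$ be the isometry groups of $W$ and $V$. A symplectic group paired with an odd orthogonal group is replaced by its metaplectic cover. Its representations are then genuine, and parabolic induction includes the usual Weil factor.

Fix an additive character $\psi$ and unitary splitting characters $\chi=\chi_V$ and $\chi_W$ as in [GT]. Let $\omega$ be the smooth Weil representation of $G\times H$. For $\Pi$ of finite length put
$$\Theta_i(\Pi)=H_i(G,\omega\otimes\Pi^\vee),\qquad \Theta=\Theta_0 .$$
For a compact open $K\subset H$, the dual of $\Theta_i(\Pi)^K$ is $\operatorname{Ext}^i_G(\omega^K,\Pi)$. For irreducible $\pi$, the big theta lift $\Theta(\pi)$ has finite length [K]. If it is nonzero, it has a unique irreducible quotient $\theta(\pi)$ [W1, GT].

Put $\epsilon_0=\epsilon$ if $E=F$ and $\epsilon_0=0$ otherwise, and set
$$l=m-n-\epsilon_0,\qquad c=\frac{l+1}{2}.$$
Thus $l\ge0$ means that $G$ is the smaller group. Our $l$ is the negative of the one in [AG, BH1].

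Let $\Delta[x,y]$ be the essentially square-integrable subrepresentation of $\chi\nu^y\times\chi\nu^{y-1}\times\dots\times\chi\nu^x$. An irreducible $\pi$ is the Langlands quotient of a standard module
$$I=\Delta_1\times\dots\times\Delta_r\rtimes\tau,\qquad \Delta_i=\delta_i\nu^{a_i},\quad a_1\ge\dots\ge a_r>0, \tag{1}$$
with $\delta_i$ square-integrable and $\tau$ tempered. Write $L(s,\pi)$ for the standard $L$-function of $\pi$ twisted by $\chi^{-1}$ [LR, Y]. It is multiplicative in (1), and it is holomorphic in $\operatorname{Re}s>0$ for tempered $\pi$. Its set of positive real poles is therefore
$$\operatorname{Pol}(\pi)=\{x>0:\ \Delta_i=\Delta[x,y]\text{ for some }i\text{ and }y\}.$$
This description is the only property of $L(s,\pi)$ that we use.

### 1.2 Previous results

The Langlands parameter of $\theta(\pi)$ is known. Atobe and Gan [AG] treated tempered $\pi$. Bakić and Hanzer treated generic metaplectic representations [BH1], and then all $\pi$ [BH2]. These results leave two basic questions open.

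**Is $\theta(\pi)$ unitary when $\pi$ is?** Not always. Li [Li] proved that it is in the stable range. Outside that range, the general results use positivity of absolutely convergent matrix coefficient integrals. They cover tempered $\pi$ and, over $\mathbb R$, representations in a "convergent range" [He, HLS, BMSZ]; see the surveys [Ş, Z]. Convergence requires $a_1<c$ in (1). Separate results for representations of Arthur type come from work on the Adams conjecture [BH3].

**Is $\Theta(\pi)=\theta(\pi)$?** Chen and Zou [CZ] proved this for $l\neq3$ when $\chi\nu^{\pm c}$ is absent from the cuspidal support of $\pi$. Hanzer [Ha] settled the tempered case for symplectic–even orthogonal pairs. An $L$-function criterion is known for type II pairs [FSX, CLLTZ]. Multiplicity one of $\theta(\pi)$ in $\Theta(\pi)$ is known for type II pairs [Wu] and for archimedean pairs [GW].

### 1.3 New results

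**Theorem A.** *Let $l\ge0$ and let $\pi$ be an irreducible unitary representation of $G$. If $L(s,\pi)$ has no pole on the real half-line $[c,\infty)$, then $\Theta(\pi)$ is zero, or irreducible and unitary.*

**Theorem B.** *Let $l\ge 0$ and let $\pi$ be any irreducible representation of $G$.*

1. *If $\Theta(\pi)\neq0$, then $\theta(\pi)$ has Jordan–Hölder multiplicity one in $\Theta(\pi)$.*
2. *If $L(s,\pi)$ is holomorphic at $s=c$, then $\Theta(\pi)$ is zero or irreducible, and $\Theta_i(\pi)=0$ for all $i>0$.*

**Theorem C.** *Let $l$ be arbitrary and $K\subset H$ compact open. Then $\omega^K$ has an explicit finite resolution whose $k$-th term is a finite sum $\bigoplus_{|\sigma|=k}\operatorname{c-ind}_{G_\sigma}^GX_\sigma$, with $G_\sigma$ compact open and $\dim X_\sigma<\infty$. Hence, for $\Pi$ of finite length,*
$$\sum_i(-1)^i\dim\Theta_i(\Pi)^K=\sum_\sigma(-1)^{|\sigma|}\dim\operatorname{Hom}_{G_\sigma}(X_\sigma,\Pi). \tag{2}$$

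The hypothesis of Theorem A concerns only the lower ends of the segments on the single line $\chi\nu^{\mathbb R}$. It holds whenever $a_1<c$. It also holds for every representation in a Bernstein component that involves no unramified twist of $\chi$, however non-tempered that representation is.

It holds in the stable range as well, except for the trivial representation of $\mathrm{Sp}(W)$ when $m=2n$. Indeed, Lemma 3.1 and the decay of unitary matrix coefficients bound the real poles by $(n+\epsilon_0-1)/2$, strictly so for nontrivial representations of $\mathrm{Sp}(W)$.

**Corollary D.** *Let $l=0$ and $\Theta(\pi)\ne0$. Then $L(s,\pi)$ has no pole on $[\frac12,\infty)$ if and only if $L(s,\theta(\pi))$ has none. In that case $\pi$ is unitary if and only if $\theta(\pi)$ is.*

Thus the Gan–Savin bijection [GS] matches these parts of the unitary duals of the metaplectic and odd orthogonal groups.

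**Sharpness.** The bound $\frac12$ cannot be increased, even for generic representations. Let $\sigma$ be the odd Weil representation of $\mathrm{Mp}_2$ attached to $\psi$. By [BH1, Prop. 3.5], $\pi_x=\nu^x\rtimes\sigma$ is irreducible for $0\le x<\frac32$, and hence unitary. For $\frac12<x<\frac32$ we have $\operatorname{Pol}(\pi_x)=\{x\}$. The lift of $\pi_x$ to $\mathrm{SO}_5$ is then $\nu^x\rtimes\mathrm{St}$ [GS], which is not unitary [ST].

The $L$-function conditions in Theorems A and B are sufficient. We do not claim that they are necessary.

### 1.4 Method

Section 2 proves Theorem C and a $G$-equivariant partition of the identity on $\omega^K$. It builds on the lattice-model arguments of Howe and Waldspurger [MVW, W1], and the resolution is modelled on that of Schneider and Stuhler [SS]. Section 3 proves Theorem B using derivatives, as in [GT, CZ, Wu], and the homological viewpoint of [APS].

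Section 4 uses the partition of the identity to invert the doubling zeta integral. This expresses the Hermitian form on the theta lift as a finite sum.

Section 5 applies the deformation argument of Vogan [V] and Barbasch–Moy [BM] (see also [Ci]) to that sum. Formula (2) replaces their linear independence theorem for tempered representations. As a result, we need no theory of types and no classification of the unitary dual.

## 2. A resolution of the Weil representation

In this section $l$ is arbitrary. Fix $K$ and put $X=\omega^K$.

### 2.1 Lattices

Let $\mathfrak o$ be the ring of integers of $E$, with uniformizer $\varpi$. Let $\mathfrak d$ be the largest fractional ideal on which $\psi_E=\psi\circ\operatorname{Tr}_{E/F}$ is trivial. Take both forms linear in the first variable, and give $\mathbb W=V\otimes_EW$ the symplectic form
$$[v\otimes w,v'\otimes w']=\operatorname{Tr}_{E/F}\big((v,v')(w,w')\big).$$
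The Heisenberg group acts on $\omega$ by unitary operators $\rho(x)$, $x\in\mathbb W$, with
$$\rho(x)\rho(y)=\psi(\tfrac12[x,y])\rho(x+y),\qquad \omega(g)\rho(x)\omega(g)^{-1}=\rho(gx).$$

Suppose $\Lambda\subset\mathbb W$ is a lattice with $\psi(\frac12[\Lambda,\Lambda])=1$, and put $\Lambda^\perp=\{x:\psi([x,\Lambda])=1\}$. By the Stone–von Neumann theorem, $\omega^\Lambda$ is nonzero, finite-dimensional and irreducible under $\rho(\Lambda^\perp)$.

For a lattice $N\subset W$ put $N^\#=\{w:(w,N)\subset\mathfrak d\}$. Let $\mathcal L$ be the poset of lattices with $N\subset N^\#$. For $N\in\mathcal L$ let $e(N)$ be the least $e\ge0$ with $\varpi^eN^\#\subset N$. We record three facts.

* **(L1)** If $N\subset L$ in $\mathcal L$, then $L\subset N^\#$ and $e(L)\le e(N)$. In particular, only finitely many $L$ lie above $N$.
* **(L2)** For each $e$, the lattices with $e(N)\le e$ form finitely many $G$-orbits. Indeed, their Gram matrices lie in a compact set of nondegenerate forms, on which the $\mathrm{GL}_n(\mathfrak o)$-orbits are open.
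* **(L3)** If $e=e(N)\ge2$, $L\in\mathcal L$ and $N\subset L\subset\varpi^{-1}N$, then $L+\varpi^{e-1}N^\#\in\mathcal L$. Indeed, $\varpi^{e-1}N^\#\subset\varpi^{-1}N$ and $(\varpi^{-1}N,\varpi^{e-1}N^\#)\subset\mathfrak d$. In particular, maximal elements of $\mathcal L$ have $e\le1$.

Choose a $K$-stable lattice $M\subset V$ with $(M,M)\subset2\varpi^2\mathfrak o$, and put $M^\dagger=\{v:(v,M)\subset\mathfrak o\}$. For $N\in\mathcal L$ set
$$\omega(N)=\omega^{M\otimes N},\qquad X(N)=\omega(N)^K .$$
These finite-dimensional spaces grow as $N$ shrinks, and they exhaust $\omega$ and $X$ respectively. Note that $(M\otimes N)^\perp=M^\dagger\otimes N^\#$.

Decompose $\omega(N)=\bigoplus_\lambda\omega(N)_\lambda$ according to the characters $\lambda$ of $\Lambda_N=M\otimes\varpi^{-1}N$ that are trivial on $M\otimes N$. Put
$$N_\lambda=\{u\in\varpi^{-1}N:\lambda(M\otimes u)=1\},\qquad \mathcal L_\lambda=\{L\in\mathcal L:N\subsetneq L\subset N_\lambda\}.$$
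For $L\in\mathcal L$ with $N\subset L\subset\varpi^{-1}N$ we then have
$$\omega(L)=\bigoplus_{\lambda:\ L\subset N_\lambda}\omega(N)_\lambda. \tag{3}$$

Suppose $e=e(N)\ge2$. Call $\lambda$ *conical* if
$$S=N_\lambda\cap(N+\varpi^{e-1}N^\#)$$
is strictly larger than $N$. The set of conical $\lambda$ is $K$-stable. If $\lambda$ is conical, then $L\mapsto L+S$ maps $\mathcal L_\lambda$ to itself by (L3). The inclusions $L\subset L+S\supset S$ then show that $\mathcal L_\lambda$ is contractible.

**Lemma 2.1.** *There is $e_0\ge2$ such that, whenever $e(N)\ge e_0$,*
$$X(N)\subset\bigoplus_{\lambda\ \mathrm{conical}}\omega(N)_\lambda .$$

*Proof.* The maximal $L\in\mathcal L$ form finitely many $G$-orbits, and $H$ commutes with $G$. So some open subgroup $K_0\subset K$ fixes $\omega^{\Lambda_L}$ pointwise for every maximal $L$. We may assume that $K_0$ embeds in the isometry group of $V$.

Write $e=e(N)$ and $\Lambda=\Lambda_N$. For $a\in M$ and $b\in\varpi^{e-1}M$, put
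$$Rv=(v,a)b,\qquad Y=R-R^*,$$
where the adjoint is $R^*v=\epsilon(v,b)a$. Then $Y\in\operatorname{Lie}H$ and $YM^\dagger\subset\varpi^{e-1}M\subset\varpi^{e-1}M^\dagger$. Choose $e_0$ so large that, for $e\geq e_0$ and all such $a,b$, the element $h=\exp Y$ is defined, lies in $K_0$, and satisfies
$$(h-1-Y)M^\dagger\subset2\varpi^eM .$$

Let $(v_i)$ be a basis of $M^\dagger$, and let $x=\sum v_i\otimes w_i$ with $w_i\in N^\#$. Then $(h-1)x\in\Lambda$ and $(h-1-Y)x\in2M\otimes N$. Also $[Yx,x]=2[Rx,x]$. Hence, for $\xi\in\omega^\Lambda$,
$$\rho(hx)\xi=\gamma(x)\rho(x)\xi,\qquad \gamma(x)=\psi([Rx,x])=\psi_E\Big(\sum_{i,j}(v_i,a)(b,v_j)(w_i,w_j)\Big). \tag{4}$$

If $x\in\Lambda^\perp=M^\dagger\otimes\varpi N^\#$, then $(w_i,w_j)\in\varpi^{2-e}\mathfrak d$, so $\gamma(x)=1$. Thus $\omega(h)$ commutes with $\rho(\Lambda^\perp)$ on $\omega^\Lambda$, and acts there by a scalar. The scalar is $1$, because $\omega^\Lambda$ contains $\omega^{\Lambda_L}\ne0$ for a maximal $L\supset N$.

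Each $\omega(N)_\lambda$ equals $\rho(x)\omega^\Lambda$ for some $x=\sum v_i\otimes w_i\in M^\dagger\otimes N^\#$, and then
$$N_\lambda=\{u\in\varpi^{-1}N:(u,w_i)\in\mathfrak d\text{ for all }i\}.$$
By (4), $h$ acts on $\omega(N)_\lambda$ by $\gamma(x)$.

Suppose a $K$-fixed vector has a nonzero $\lambda$-component. Then $\gamma(x)=1$ for all $a,b$, which gives $\varpi^{e-1}(w_i,w_j)\in\mathfrak d$ for all $i,j$. So every $\varpi^{e-1}w_i$ lies in $N_\lambda$. If one of these vectors is not in $N$, then $\lambda$ is conical. If all of them are in $N$, then $\varpi^{e-1}N^\#\subset N_\lambda$, and again $\lambda$ is conical. ∎

Put $\mathcal L_0=\{L\in\mathcal L:e(L)<e_0\}$.

### 2.2 Proof of Theorem C

For $\mathcal S\subset\mathcal L$ put
$$C_k(\mathcal S)=\bigoplus_{L_0\subsetneq\dots\subsetneq L_k\text{ in }\mathcal S}X(L_k).$$
This is a subcomplex of the simplicial chain complex of $\mathcal S$ with constant coefficients $X$. By (L1) and (L2), $C_\bullet(\mathcal L_0)$ has the form stated in Theorem C, with $\sigma$ running over the $G$-orbits of chains. We show that it resolves $X$.

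The complex $C_\bullet(\{L\supset N\})$ resolves $X(N)$, since adjoining $N$ to a chain is a contracting homotopy. Taking the directed union over $N$, we see that $C_\bullet(\mathcal L)$ resolves $X$.

Now pass from $\mathcal L_0$ to $\mathcal L$ by adding lattices in order of increasing index $[N^\#:N]$. A newly added $N$ can only be the smallest member of a chain. So each successive quotient is a direct sum of shifts of the augmented complexes
$$C_\bullet(\{L\supsetneq N\})\to X(N),\qquad e(N)\ge e_0.$$
It suffices to show that these are exact.

The retraction $rL=L\cap\varpi^{-1}N$ preserves our coefficient spaces. So does the prism homotopy
$$(L_0,\dots,L_k)\mapsto\sum_i(-1)^i(rL_0,\dots,rL_i,L_i,\dots,L_k).$$
We may therefore restrict to $N\subsetneq L\subset\varpi^{-1}N$. By (3), the resulting complex is the $K$-fixed part of
$$\bigoplus_\lambda\widetilde C_\bullet(\mathcal L_\lambda;\mathbb C)\otimes\omega(N)_\lambda,$$
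where $\widetilde C_\bullet$ denotes the augmented simplicial chain complex. The sum over conical $\lambda$ is exact. The remaining sum has no $K$-fixed vectors, by Lemma 2.1. This proves exactness.

The terms of the resolution are projective, so (2) follows by Frobenius reciprocity. ∎

In particular, all $\Theta_i(\Pi)$ are admissible.

### 2.3 A partition of the identity

**Proposition 2.2.** *There are self-adjoint operators $Q_L$ on $X$, for $L\in\mathcal L_0$, with image in $X(L)$ and $Q_{gL}=gQ_Lg^{-1}$, such that*
$$\xi=\sum_{L\in\mathcal L_0,\ L\supset N}Q_L\xi\qquad\text{for all }N\in\mathcal L,\ \xi\in X(N). \tag{5}$$

*Proof.* Let $p_N$ be the orthogonal projection onto $\omega(N)$. It commutes with $K$. Let $\mu$ be the Möbius function of $\mathcal L$, and put
$$Q_N=\sum_{L\supset N}\mu(N,L)p_L .$$
By Möbius inversion, $p_N=\sum_{L\supset N}Q_L$. It remains to show that $Q_NX=0$ when $e(N)\ge e_0$.

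The interval $[N,L]$ is the lattice of all submodules of $L/N$. So $\mu(N,L)=0$ unless $L/N$ is semisimple, that is, unless $L\subset\varpi^{-1}N$. By (3), $Q_N$ acts on $\omega(N)_\lambda$ by
$$1+\sum_{L\in\mathcal L_\lambda}\mu(N,L).$$
By Hall's formula for $\mu$, this is $1$ minus the Euler characteristic of $\mathcal L_\lambda$. It therefore vanishes for conical $\lambda$. Since $Q_N=Q_Np_N$, Lemma 2.1 finishes the proof. ∎

## 3. The big theta lift

From now on $l\ge0$, so $c\ge\frac12$.

### 3.1 Derivatives

For an admissible representation $\Pi$ of $G$ and $x\in\mathbb R$, take the normalized Jacquet module along the stabilizer of an isotropic line. Let $D_x\Pi$ be its generalized $\chi_V\nu^x$-eigenspace for $\mathrm{GL}_1$, viewed as a representation of the next smaller group in the Witt tower. It is zero if $W$ is anisotropic. Define $D_x$ for $H$ in the same way, using $\chi_W$. These functors are exact.

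Write $\Theta^k_i$ for the lift of relative size $k$ between the two given towers. We use four known facts.

**(F1)** For any relative size $k$ there is a long exact sequence
$$\dots\to\Theta^k_i(D_x\Pi)\to D_x\Theta^k_i(\Pi)\to\delta_{x,(1-k)/2}\,\Theta_i^{k-2}(\Pi)\to\Theta^k_{i-1}(D_x\Pi)\to\cdots$$
Here $\delta$ is the Kronecker symbol, and lifts to nonexistent spaces are zero. This is the homology sequence of Kudla's two-step filtration of the Jacquet module of $\omega$ ([K]; [AG, §5]). The quotient of that filtration is $\chi_W\nu^{(1-k)/2}\otimes\omega_{V_0,W}$, and its submodule is induced from $C_c^\infty(E^\times)\otimes\omega_{V_0,W_0}$. The subscript $0$ means that a hyperbolic plane has been removed.

**(F2)** Let $x\ne0$, let $\pi$ be irreducible, and let $k$ be maximal with $D_x^k\pi\ne0$. Then $D_x^k\pi$ has length $k!$, and all its constituents are isomorphic ([J, Lemma 3.1.3]; [CZ, §3]).

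**(F3)** If $\pi$ is irreducible and $k$ is sufficiently large, then $\Theta^k(\pi)$ is irreducible or zero, and $\Theta_i^k(\pi)=0$ for $i>0$ [CZ, §§5–6].

**(F4)** The functor $\Pi^*=(\Pi^\vee)^{\mathrm{MVW}}$ is exact and contravariant, and it fixes irreducible representations ([MVW]; [AG, §2]). Both it and the Hermitian dual $\Pi^h=\overline{\Pi^\vee}$ commute with $D_x$. This follows from Casselman's duality for Jacquet modules, because the opposite parabolic is conjugate to the given one by an element acting on $\mathrm{GL}_1$ as $a\mapsto\bar a^{-1}$.

Put
$$D^{(t)}=D_{-c}D_{-c-1}\cdots D_{-c-t+1}.$$
Call a finite-length representation $\Pi$ *regular* if $D^{(t)}\Pi=0$ for all $t\ge1$. Let $\mathcal C$ be the category of finite-length $\Pi$ with
$$D_{-x}\Pi=0\quad\text{for all real }x\ge c.$$
Objects of $\mathcal C$ are regular. Both classes are closed under subquotients, extensions and Hermitian duals. Tempered representations lie in $\mathcal C$, by Casselman's criterion.

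**Lemma 3.1.** *Let $\pi$ be irreducible, with standard module $I$.*

1. *If $c\notin\operatorname{Pol}(\pi)$, then $I$ is regular.*
2. *The conditions $\operatorname{Pol}(\pi)\cap[c,\infty)=\emptyset$, $I\in\mathcal C$ and $\pi\in\mathcal C$ are equivalent.*

*Proof.* Suppose $D_{z_t}\cdots D_{z_1}I\ne0$ with $z_1<\dots<z_t<0$. By the geometric lemma, $(z_1,\dots,z_t)$ is a shuffle of a sequence of exponents of $\tau$ and of initial pieces of the sequences
$$(y_i,y_i-1,\dots),\qquad(-x_i,-x_i-1,\dots),$$
taken over those $i$ for which $\Delta_i$ has the form $\Delta[x_i,y_i]$.

The first exponent from $\tau$ would be nonnegative, and $y_i>0$. So only pieces of the last kind occur. They have length at most one, since the $z_j$ increase. Hence every $-z_j$ lies in $\operatorname{Pol}(\pi)$. This proves part 1, and shows that the first condition in part 2 implies the second. The second clearly implies the third.

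Finally, suppose $x=\max\operatorname{Pol}(\pi)\ge c$, say $\Delta_i=\Delta[x,y]$. No $\Delta_j$ with $j<i$ is linked to $\Delta_i$, since it would have a larger lower end. So we may assume $i=1$. The embedding form of the Langlands classification gives $\pi\hookrightarrow\Delta[-y,-x]\rtimes\Pi'$ for some $\Pi'$. Hence $D_{-x}\pi\ne0$. ∎

### 3.2 Proof of Theorem B

**Step 1: descent from large lifts.** Let $\pi$ be regular and irreducible. Use (F1) with $k=l+2t$ and $x=-c-t+1=(1-k)/2$, and apply $D^{(t-1)}$ to the sequence.

By (F1), each factor of $D^{(t-1)}$ commutes with $\Theta^k_i$. The terms $\Theta_i^k(D_x\pi)$ therefore become $\Theta_i^k(D^{(t)}\pi)=0$. We obtain
$$D^{(t)}\Theta_i^{l+2t}(\pi)\cong D^{(t-1)}\Theta_i^{l+2t-2}(\pi),$$
and hence
$$\Theta_i(\pi)\cong D^{(t)}\Theta_i^{l+2t}(\pi)\qquad\text{for all }t.$$
Take $t$ large. By (F3) and (F4),
$$\Theta_i(\pi)=0\quad(i>0),\qquad\Theta(\pi)^*\cong\Theta(\pi). \tag{6}$$

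**Step 2: irreducibility on $\mathcal C$.** Let $\pi\in\mathcal C$ be irreducible. By (F1),
$$\Theta^l(\pi)=D_{-c}\Theta^{l+2}(\pi),\qquad D_{-c}\Theta^l(\pi)=\Theta^l(D_{-c}\pi)=0 .$$
By (F2), if $\Theta^{l+2}(\pi)$ is irreducible or zero, then so is $\Theta^l(\pi)$. The category $\mathcal C$ grows with $l$. So descending induction from (F3) shows that $\Theta(\pi)$ is irreducible or zero.

**Step 3: multiplicity one.** We use induction on $n$. Let $\sigma=\theta(\pi)\neq0$. By Step 2 we may assume that $D_x\pi\ne0$ for some $x\le-c$. Let $k\ge1$ be maximal with $D_x^k\pi\ne0$, and let $\pi_0$ be the constituent of $D_x^k\pi$.

Let $\Theta'$ denote the lift in the opposite direction. Since $x\ne(1\pm l)/2$, (F1) shows that $D_x$ commutes with both $\Theta$ and $\Theta'$. Thus $D_x^{k+1}\Theta(\pi)=0$, and so $D_x^{k+1}\sigma=0$. The surjection $\Theta'(\sigma)\to\pi$ gives a surjection $\Theta'(D_x^k\sigma)\to\pi_0$.

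Hence $D_x^k\sigma\ne0$. By (F2), it consists of $k!$ copies of an irreducible $\sigma_0$. The last surjection is a nonzero invariant functional on $\omega_0\otimes(D_x^k\sigma)^\vee\otimes\pi_0^\vee$, where $\omega_0$ is the smaller Weil representation. Filtering the middle factor gives $\sigma_0=\theta(\pi_0)$. Since $\Theta$ is half exact,
$$k!\,[\Theta(\pi):\sigma]\le[D_x^k\Theta(\pi):\sigma_0]=[\Theta(D_x^k\pi):\sigma_0]\le k!\,[\Theta(\pi_0):\sigma_0]=k!.$$
This proves part 1.

**Step 4: irreducibility in general.** If $c\notin\operatorname{Pol}(\pi)$, then $\pi$ is regular by Lemma 3.1, so (6) holds. Suppose $\Theta(\pi)\ne0$. By self-duality, its unique irreducible quotient $\theta(\pi)$ is also a submodule. By Step 3, this submodule is not contained in the unique maximal proper submodule. So it is all of $\Theta(\pi)$. ∎

## 4. Inverting the zeta integral

Let $\pi$ be irreducible and regular. We write $\langle\, ,\rangle$ both for the inner product on $\omega$ and for the sesquilinear pairing of $\pi$ with $\pi^h$. Let $q$ be the residue cardinality of $E$.

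### 4.1 The regularized integral

Let $G^\square$ be the group of the doubled space $W\oplus W^-$, and let $\iota:G\times G\to G^\square$ be the natural map. Let $\mathcal I(s)$ be the representation induced from $\chi|\det|_E^s$ on the stabilizer of the diagonal $W^\Delta$. A *holomorphic section* is one whose restriction to a maximal compact subgroup is a Laurent polynomial in $q^{s}$. Put $s_0=l/2$. We recall the following from the doubling method ([LR]; [Y]; [KR]; [GT, §3]).

* **(Z1)** For $\xi,\varphi\in\omega$ there is a unique $f_{\xi,\varphi}\in\mathcal I(s_0)$ with $f_{\xi,\varphi}(\iota(g,1))=\langle g\xi,\varphi\rangle$.
* **(Z2)** For a holomorphic section $f_s$, the integral $\int_Gf_s(\iota(g^{-1},1))\langle gv,v'\rangle\,dg$ converges absolutely for $\operatorname{Re}s\gg0$. It is rational in $q^{-s}$, with a denominator depending only on $\pi$.
* **(Z3)** $\mathcal I(s_0)$ has a finite $G\times G$-stable filtration. Its bottom piece consists of the sections supported on the open orbit. As representations of the first copy of $G$, the other pieces have the form $\chi|\det_t|_E^{s_0+t/2}\rtimes\Pi_t$, with $t\ge1$ and $\Pi_t$ smooth.

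**Lemma 4.1.** *The integrals in (Z2) are holomorphic at $s_0$, and their values there depend only on $f_{s_0}$, $v$ and $v'$.*

*Proof.* This is the boundary argument of [KR]. A section vanishing at $s_0$ is divisible by $q^{-s}-q^{-s_0}$, so the second assertion follows from the first.

Suppose there is a pole at $s_0$, and take the Laurent coefficient of the highest order that occurs. For suitable $v$, it defines a nonzero $G$-map $\mathcal I(s_0)\to\pi$ that vanishes on the bottom piece. So there is a nonzero map
$$\chi|{\det}_t|_E^{s_0+t/2}\rtimes\Pi_t\to\pi$$
for some $t\ge1$. By second adjointness and conjugation of the opposite parabolic, the character $\chi|\det_t|_E^{-s_0-t/2}$ of $\mathrm{GL}_t$ occurs in a Jacquet module of $\pi$. Its sequence of exponents is $(-c-t+1,\dots,-c)$. Thus $D^{(t)}\pi\ne0$, contrary to regularity. ∎

For $v\in\pi$ and $v'\in\pi^h$, let $Z(\xi,\varphi,v,v')$ be the value attached to $f_{\xi,\varphi}$. It is invariant under the diagonal action of $H$ on $(\xi,\varphi)$.

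For any lattices $A,L\subset W$ we have, by analytic continuation,
$$Z(\xi,\varphi,v,v')=\int_G\langle\xi,g\varphi\rangle\langle gv,v'\rangle\,[A:A\cap gL]^{-s}\,dg\ \Big|_{s=0}. \tag{7}$$
To see this, identify $W^\Delta$ with $W$ and give $A$ volume one. The function
$$d(y)=\operatorname{vol}\big(W^\Delta\cap y(A\oplus L)\big)$$
on $G^\square$ is locally constant, and it transforms by $|\det|_E$ under the stabilizer of $W^\Delta$. Also $d(\iota(g^{-1},1))=[A:A\cap gL]^{-1}$. So $f_{\xi,\varphi}\,d^{\,s}$ is a holomorphic section of $\mathcal I(s_0+s)$, which gives (7).

Changing variables in (7) shows that $Z$ is $G$-invariant in $(\varphi,v)$ and in $(\xi,v')$, and that
$$\overline{Z_\pi(\xi,\varphi,v,v')}=Z_{\pi^h}(\varphi,\xi,v',v). \tag{8}$$
Define $T_{\varphi,v}\in\operatorname{Hom}_G(\omega,\pi)$ by
$$\langle T_{\varphi,v}\xi,v'\rangle=Z(\xi,\varphi,v,v').$$

### 4.2 The inversion formula

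**Proposition 4.2.** *There are finitely many $\varphi_j\in X=\omega^K$ and $\kappa_j\in\mathbb R$ such that, for every regular irreducible $\pi$ and every $T\in\operatorname{Hom}_G(X,\pi)$,*
$$T=\sum_j\kappa_j\,T_{\varphi_j,T\varphi_j}\big|_X. \tag{9}$$

*Proof.* Choose representatives $L$ for the $G$-orbits in $\mathcal L_0$. For each, choose an orthonormal eigenbasis of $Q_L$ on $X(L)$. List all these vectors as $\varphi_j$, with corresponding lattices $L_j$. Let $\kappa_j$ be the eigenvalue of $\varphi_j$ divided by the volume of the stabilizer of $L_j$.

Let $\xi\in X$, and choose $A\in\mathcal L$ with $\xi\in X(A)$. For an integer $s\ge n$, choose $s$ independent Haar-random vectors in $A$. Almost surely they generate a full lattice $N\subset A$. Then $N\in\mathcal L$ and $\xi\in X(N)$, so (5) gives
$$\langle T\xi,v'\rangle=\sum_{L\in\mathcal L_0,\ L\supset N}\langle TQ_L\xi,v'\rangle .$$
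The probability that $L\supset N$ is $[A:A\cap L]^{-s}$. Taking expectations,
$$\begin{aligned}\langle T\xi,v'\rangle&=\sum_{L\in\mathcal L_0}[A:A\cap L]^{-s}\langle TQ_L\xi,v'\rangle\\&=\sum_j\kappa_j\int_G\langle\xi,g\varphi_j\rangle\langle gT\varphi_j,v'\rangle\,[A:A\cap gL_j]^{-s}\,dg .\end{aligned}$$
For large $s$, the absolute convergence in (Z2) justifies the interchange of sum and expectation.

The last expression is rational in $q^{-s}$, and it equals $\langle T\xi,v'\rangle$ at all large integers $s$. So it is constant. Evaluating at $s=0$ with (7) gives (9). ∎

For any admissible $\Pi$, put $\mathcal F(\Pi)=\operatorname{Hom}_G(X,\Pi)$ and define
$$B(T,T')=\sum_j\kappa_j\langle T\varphi_j,T'\varphi_j\rangle,\qquad T\in\mathcal F(\Pi),\ T'\in\mathcal F(\Pi^h). \tag{10}$$
An invariant Hermitian form on $\Pi$ turns $B$ into a Hermitian form on $\mathcal F(\Pi)$. The $\kappa_j$ may have either sign, so positivity is not evident from (10).

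**Proposition 4.3.**

1. *If $\pi$ is regular, irreducible and Hermitian, and $\varphi,\varphi'\in X$, then $B(T_{\varphi,v},T_{\varphi',v'})=Z(\varphi',\varphi,v,v')$.*
2. *The pairing (10) is perfect for every $\Pi\in\mathcal C$.*
3. *If $\tau$ is irreducible and tempered, with its invariant inner product, then $B$ is positive definite on $\mathcal F(\tau)$.*

*Proof.* Let $\pi$ be regular and irreducible. Apply (9) to $T'\in\mathcal F(\pi^h)$ and use (8). For $\varphi\in X$ and $v\in\pi$ this gives
$$\langle v,T'\varphi\rangle=\sum_j\kappa_jZ(\varphi_j,\varphi,v,T'\varphi_j)=B(T_{\varphi,v},T').$$
Taking $T'=T_{\varphi',v'}$ and using (8) again proves part 1.

The same identity shows that $B$ has no right kernel. By symmetry it has no left kernel, so it is perfect for $\pi$. By (6), $\mathcal F$ is exact on $\mathcal C$. The map $\mathcal F(\Pi)\to\mathcal F(\Pi^h)^h$ defined by $B$ is natural in $\Pi$, so part 2 follows from the five lemma.

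For part 3, the $T_{\varphi,v}$ with $\varphi\in X$ span $\mathcal F(\tau)$, by (9). Since $l\ge0$, the matrix coefficients of $\omega$ are integrable against Harish-Chandra's function $\Xi$ [Li, §3]. So (7) converges absolutely at $s=0$. By parts 1 and 2 it suffices to show that, for any finite families $\xi_i\in\omega$ and $v_i\in\tau$,
$$\sum_{i,j}\int_G\overline{\langle g\xi_i,\xi_j\rangle}\,\langle gv_i,v_j\rangle\,dg\ge0 .$$

This is the positivity theorem of [He] and [HLS, Theorem A.5], whose proof we recall. If the $v_i$ are replaced by functions $f_i\in C_c^\infty(G)$ in the regular representation, the sum equals
$$\Big\|\sum_i\int_G\overline{f_i(g)}\,g^{-1}\xi_i\,dg\Big\|^2 .$$
The matrix $(\langle gv_i,v_j\rangle)$ is a pointwise limit of the corresponding matrices for multiples of the regular representation. The approximating vectors may be taken bounded and fixed by one open subgroup. Their coefficients are then uniformly $O(\Xi)$ by [CHH], so dominated convergence applies. ∎

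## 5. Signatures

### 5.1 Test data

A *test datum* is a representation $X$ of $G$ with a finite resolution by finitely generated projectives, together with finitely many $\varphi_j\in X$ and $\kappa_j\in\mathbb R$. With $\mathcal F=\operatorname{Hom}_G(X,-)$ and $B$ defined by (10), we require:

* **(T1)** $\operatorname{Ext}^i_G(X,\Pi)=0$ for $i>0$ and $\Pi\in\mathcal C$.
* **(T2)** $B$ is perfect for $\Pi\in\mathcal C$.
* **(T3)** $B$ is positive definite for irreducible tempered representations.
* **(T4)** The additive function $\dim\mathcal F$ on the Grothendieck group of $\mathcal C$ depends only on restrictions to compact open subgroups.

We need two kinds of test data. The first is $X=\omega^K$, which qualifies by (6), Proposition 4.3 and Theorem C. The second is $X=\operatorname{c-ind}_J^G\eta$, for $J$ compact open and $\eta$ irreducible, with $(\varphi_j)$ an orthonormal basis of $\eta$ and all $\kappa_j=1$. For these the four conditions are immediate.

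A *Hermitian object* is a $\Pi\in\mathcal C$ with a nondegenerate invariant Hermitian form. Let $\operatorname{sig}\mathcal F(\Pi)$ be the number of positive minus the number of negative eigenvalues of $B$. Call $\Pi$ *expandable* if there is a finite integral combination $S(\Pi)$ of irreducible tempered representations such that
$$\operatorname{sig}\mathcal F(\Pi)=\dim\mathcal F(S(\Pi))\qquad\text{for every test datum.}$$
This property is unchanged when the form is multiplied by a nonzero real number. Irreducible tempered representations are expandable, by (T3).

**Lemma 5.1.** *A Hermitian object is expandable if all its Hermitian irreducible subquotients are.*

*Proof.* Use induction on the length. Let $\sigma\subset\Pi$ be irreducible. If the form is nonzero on $\sigma$, then $\Pi=\sigma\oplus\sigma^\perp$, and signatures add.

Otherwise $\mathcal F(\sigma)$ is isotropic. By (T2) for $\sigma$, its annihilator is the kernel of $\mathcal F(\Pi)\to\mathcal F(\sigma^h)$, which is $\mathcal F(\sigma^\perp)$. By exactness, $\operatorname{sig}\mathcal F(\Pi)=\operatorname{sig}\mathcal F(\sigma^\perp/\sigma)$. ∎

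### 5.2 Deformation

Let $\pi\in\mathcal C$ be irreducible, Hermitian and non-tempered, with standard module (1). Consider
$$I_t=\delta_1\nu^{ta_1}\times\dots\times\delta_r\nu^{ta_r}\rtimes\tau,\qquad0\le t\le1,$$
realized on one vector space. The lower ends of the segments decrease as $t$ decreases, and $I_0$ is tempered. So Lemma 3.1 gives
$$I_t\in\mathcal C\qquad\text{for all }t\in[0,1].$$
This is where the hypothesis on the whole half-line $[c,\infty)$ is used.

By Mackey theory, the restriction of $I_t$ to a compact open subgroup does not depend on $t$. So $\dim\mathcal F(I_t)$ is constant, by (T4).

We use two standard facts about the Langlands classification and intertwining operators. See [BW, Ch. XI], [W2] and [BM], and see [BJ, WL] for full orthogonal groups and covers.

* **(S1)** For $t>0$, the Langlands quotient $J_t$ has multiplicity one in $I_t$. Every other constituent has a Langlands exponent of strictly smaller norm. Moreover, $I_t=J_t$ for all but finitely many $t\in(0,1]$.
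* **(S2)** The long intertwining operator gives a nonzero meromorphic family $\beta_t$ of invariant Hermitian forms on $I_t$. Near any $t_0$, some multiple $(t-t_0)^k\beta_t$ is analytic and nonzero at $t_0$. If $t_0>0$, its value at $t_0$ is pulled back from $J_{t_0}$.

Fix $t_0\in[0,1]$, put $u=t-t_0$, and let $\beta$ be the normalized family in (S2). Let $\mathcal O$ be the ring of convergent power series in $u$. The family $I_t$ defines an admissible representation $\mathbf I$ of $G$ over $\mathcal O$, with $\mathbf I/u\mathbf I=I_{t_0}$. Put
$$\mathbf I^j=\{v\in\mathbf I:\beta(v,\mathbf I)\subset u^j\mathcal O\}.$$
The images $I^j$ of the $\mathbf I^j$ in $I_{t_0}$ form the finite Jantzen filtration. Each quotient $\mathrm{gr}^j=I^j/I^{j+1}$ carries the nondegenerate form $u^{-j}\beta|_{u=0}$ [V, §3]. If $t_0>0$, then $\mathrm{gr}^0=J_{t_0}$.

**Lemma 5.2.** *Fix a test datum. For $t\in[0,1]$ sufficiently close to $t_0$ and different from it, the form $\beta$ satisfies*
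$$\operatorname{sig}\mathcal F(I_t)=\sum_j\operatorname{sgn}(t-t_0)^j\operatorname{sig}\mathcal F(\mathrm{gr}^j). \tag{11}$$

*Proof.* Let $\mathbf M$ be the kernel of $\mathbf I^j\to I^j$. It is torsion-free, and $\mathbf M/u\mathbf M$ is a subquotient of $\mathbf I/u^{j+2}\mathbf I$. Hence $\mathbf M/u\mathbf M\in\mathcal C$.

By (T1), multiplication by $u$ is surjective on $\operatorname{Ext}^1_G(X,\mathbf M)$. This $\mathcal O$-module is finitely generated, by the finite resolution of $X$. So it vanishes by Nakayama's lemma. Together with (T1), this shows that $\mathcal F(\mathbf I^j)\to\mathcal F(\mathrm{gr}^j)$ is surjective.

For each $j$, lift a basis of $\mathcal F(\mathrm{gr}^j)$ to $\mathcal F(\mathbf I^j)$. Since $X$ is finitely presented, these lifts can be specialized at all small $u$. By exactness, together they form a basis of $\mathcal F(I_{t_0})$ at $u=0$. By constancy of dimension, they form a basis of $\mathcal F(I_t)$ for small $u$.

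In this basis, the $(i,j)$ block of the Gram matrix of $B$ is divisible by $u^{\max(i,j)}$. The $(j,j)$ block is $u^j(B_j+O(u))$, where $B_j$ is the Gram matrix on $\mathcal F(\mathrm{gr}^j)$. Divide the basis vectors of level $j$ by $|u|^{j/2}$. As $u\to0^\pm$, the Gram matrix tends to $\bigoplus_j(\pm1)^jB_j$. This limit is nondegenerate by (T2), which proves (11). ∎

**Proposition 5.3.** *Every irreducible Hermitian $\pi\in\mathcal C$ is expandable.*

*Proof.* Let $b(\pi)$ be the squared norm of the real part of the cuspidal support of $\pi$, minus the squared norm of its Langlands exponent. By orthogonality, $b(\pi)$ is the squared norm of the real part of the cuspidal support of $\delta_1\otimes\dots\otimes\delta_r\otimes\tau$.

By Harish-Chandra's finiteness theorem for discrete series [W2, WL], $b$ takes finitely many values on each Bernstein component. We use descending induction on $b$ within one component. Tempered representations are expandable, so assume that $\pi$ is not tempered.

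For $t>0$ we have $b(J_t)=b(\pi)$. By (S1), every other constituent of $I_t$ has larger $b$, and it lies in $\mathcal C$. By induction and Lemma 5.1, at any $t_0>0$ all $\mathrm{gr}^j$ with $j\ge1$ are expandable. At $t_0=0$ all constituents are tempered, so every $\mathrm{gr}^j$ is expandable.

Subdivide $[0,1]$ at the finitely many reducibility points of $I_t$ and the zeros and poles of $\beta_t$. On each open subinterval, Lemma 5.2 shows that $\operatorname{sig}\mathcal F(I_t)$ is locally constant, hence constant, for every test datum. So at each subdivision point $t_0$, formula (11) holds throughout the adjacent subintervals, for all test data at once.

Formula (11) at $t_0=0$ shows that $I_t$ is expandable on the first subinterval. At each later subdivision point, (11) from the left shows that $\mathrm{gr}^0=J_{t_0}$ is expandable. Then (11) from the right shows that $I_t$ is expandable on the next subinterval. After finitely many steps we reach $J_1=\pi$. ∎

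### 5.3 Proof of Theorem A

Let $\pi$ be as in Theorem A, with its invariant inner product. By Lemma 3.1, $\pi\in\mathcal C$. Let $S(\pi)$ be given by Proposition 5.3.

For the test datum $\operatorname{c-ind}_J^G\eta$, the form $B$ is positive definite, because $\pi$ is unitary. Therefore
$$\dim\operatorname{Hom}_J(\eta,\pi)=\dim\operatorname{Hom}_J(\eta,S(\pi))\qquad\text{for all }J\text{ and }\eta.$$
So $\pi$ and $S(\pi)$ have the same restriction to every compact open subgroup of $G$.

Now take the test datum $\omega^K$. By (T4),
$$\operatorname{sig}\mathcal F(\pi)=\dim\mathcal F(S(\pi))=\dim\mathcal F(\pi).$$
Thus $B$ is positive definite on $\operatorname{Hom}_G(\omega^K,\pi)$ for every $K$.

By Proposition 4.3(1), the $H$-invariant Hermitian form
$$(\bar\varphi\otimes v,\ \bar\varphi'\otimes v')\longmapsto Z(\varphi',\varphi,v,v')$$
on $\bar\omega\otimes\pi$ is therefore positive semidefinite. It descends to $(\bar\omega\otimes\pi)_G=\overline{\Theta(\pi)}$.

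Suppose $\Theta(\pi)\ne0$. Then the form is nonzero by (9), and $\Theta(\pi)$ is irreducible by Theorem B. So the form is positive definite, and $\Theta(\pi)$ is unitary. ∎

### 5.4 Proof of Corollary D

When $l=0$, we have $c=\frac12$ in both directions. By (F1), $D_{-x}$ commutes with both lifts for $x\ge\frac12$. So $\pi$ lies in the category $\mathcal C$ for $G$ if and only if $\theta(\pi)$ lies in the corresponding category for $H$. Now apply Lemma 3.1 and Theorem A in both directions. ∎
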